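\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Vc}{\mathcal V}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Cc}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\rh}{\rho^{\mathrm h}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The string hypothesis]
{The string hypothesis for the Heisenberg chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in the thermodynamic limit, the Bethe roots of the XXX
Heisenberg chain form strings with exponentially small deviations. This holds
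in bounded regions for all eigenstates of macroscopic spin, and in the whole
plane for typical eigenstates at any positive temperature and magnetic field.
We also prove that the Gaudin--Takahashi equations give the densities of
strings and the free energy.
\end{abstract}

\maketitle

\section{Introduction}

The integrals of motion of the periodic Heisenberg chain form a commutative
algebra acting on $(\C^2)^{\otimes L}$. It is the image of the homogeneous
Bethe subalgebra of the group algebra of the symmetric group \cite{MTV2}, and
it contains the Hamiltonian
\[
H=\sum_{j=1}^L(\sigma_{j,j+1}-1),
\]
where $\sigma_{j,j+1}$ transposes two neighboring factors. Mukhin, Tarasov,
and Varchenko identified its spectrum with a fiber of the discrete Wronski map
\cite{MTV1}, \cite{MTV2}. In particular, an eigenstate of spin $L/2-M$ is
labeled by a polynomial $Q$ of degree $M$. The zeros of $Q$ are called the
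\emph{Bethe roots}.

In this paper we use that description to locate the Bethe roots for large $L$.
Say that roots $u_1,\dots,u_n$ form a \emph{$\delta$-string} of length $n$
with center $x\in\R$ if
\[
|u_j-x-i(n+1-2j)/2|\le\delta,\qquad j=1,\dots,n.
\]
The \emph{string hypothesis}, which goes back to Bethe \cite{B}, predicts that
the roots group into strings with $\delta$ exponentially small in $L$.

We prove this for every eigenstate whose spin is at least a fixed fraction of
$L$. In any fixed disc, all but $\eps L$ roots form disjoint $e^{-cL}$-strings,
see Theorem~\ref{all}. The limiting densities $\rho_n$ of centers satisfy the
Bethe--Takahashi equations
\begin{equation}\label{BT}
\rho_n+\rh_n=K*(\rh_{n-1}+\rh_{n+1}),\quad n\ge1,
\qquad K(x)=\frac1{2\cosh\pi x},
\end{equation}
where $\rh_n\ge0$ are the densities of holes and $\rh_0$ is the unit mass at $0$.

Assuming the string hypothesis, Gaudin \cite{G} and Takahashi \cite{T}
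obtained equations for the thermodynamics of the chain. Let $Z$ be twice the
third component of the total spin, and let $\beta,h\in\R$. Both signs of
$\beta$ are allowed, which covers the ferromagnet and the antiferromagnet.
The equations are
\begin{equation}\label{GT}
\log\eta_n=-2\pi\beta\,\delta_{n,1}K+K*\log\bigl((1+\eta_{n-1})(1+\eta_{n+1})\bigr),
\qquad \lim_{n\to\infty}\frac{\log\eta_n}n=2|h|,
\end{equation}
where $\eta_0=0$. We prove, for all $\beta$ and $h$, their formula
\begin{equation}\label{free}
\lim_{L\to\infty}\frac1L\log\tr e^{-\beta H+hZ}
=2\beta\log2+\int_\R K\log(1+\eta_1)\,dx,
\end{equation}
see Theorem~\ref{pressure}. We also prove that an eigenstate drawn from the
Gibbs distribution satisfies the string hypothesis, with densities determined
by \eqref{BT} and $\rh_n=\eta_n\rho_n$, see Theorem~\ref{gibbs}. The case
$h=0$, where the spin is $o(L)$, is included.

\begin{example}
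Let $\beta=h=0$, so that all $2^L$ eigenvectors are equally likely. Then
$\eta_n=n(n+2)$ and
\[
\rho_n=\frac1{2(n+1)}\Bigl(\frac{a_n}n-\frac{a_{n+2}}{n+2}\Bigr),
\qquad a_n(x)=\frac n{2\pi(x^2+n^2/4)}.
\]
So for almost all eigenvectors, the strings of length $n$ contain
asymptotically the fraction $2/((n+1)(n+2))$ of the roots.
\end{example}

As a statement about every root, the hypothesis is false, see \cite{BVV},
\cite{EKS}, \cite{Su}. Those counterexamples involve either $o(L)$ roots or
roots that leave every bounded set. Condensation of the real roots of ground
states and of states close to them is proved in \cite{Ko}. The analogue of
\eqref{free} for the repulsive Bose gas, which has no strings, is proved in
\cite{DLP}.

Equations of type \eqref{GT} have also been derived from the quantum transfer
matrix \cite{Sz}, under assumptions on the zeros of its eigenvalues, see
\cite{Kl}, \cite{KSS}. The quantum transfer matrix method for the XXZ chain
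was made rigorous at sufficiently high temperature in \cite{GGKS}; see
\cite{FGK} for low temperature in the massless regime. Existence and
uniqueness for finite systems of type \eqref{GT} are treated in \cite{HR}.
We know of no earlier proof that a positive proportion of roots form strings
in typical eigenstates, or of \eqref{free} at all temperatures.

The idea we take from \cite{MTV2} is to convert Hermitian properties of the
Bethe algebra into statements about polynomials with a given discrete
Wronskian. There, self-adjointness implies that the polynomials are real.
Here we add the unitarity of the $R$-matrix, which bounds all their Casorati
determinants on a horizontal line. The maximum principle then shows which
terms of the Pl\"ucker relations are exponentially small. In a
Hilbert--Schmidt sense, such an asymptotic inversion relation was found in
\cite{IMP}. The link between transfer matrices and holes was derived from the
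string hypothesis in \cite{IQDB}. Subharmonic limits of linear identities are
a tool of value distribution theory \cite{ES}, and estimates coming from the
Gaudin-type Bethe algebra have been applied in that theory in \cite{EZ}.

We leave open whether the hypothesis holds for \emph{every} sequence of
eigenstates of spin $o(L)$. For such sequences we have only a sufficient
condition, see Proposition~\ref{macro}.

Section~\ref{algebra} recalls the Bethe algebra. Sections~\ref{transfer}
and~\ref{roots} describe the limits of transfer matrices and of Bethe roots,
and Section~\ref{strings} constructs the strings. In Sections~\ref{tba}
and~\ref{aux} we solve equations \eqref{GT} and realize their solutions in the
Bethe algebra of an auxiliary chain. Gibbs states are considered in
Section~\ref{thermal}. One technical proof is postponed to the Appendix.

\section{Bethe algebra of the Heisenberg chain}\label{algebra}

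Write $f^{[k]}(u)=f(u+ik/2)$ and $f^\pm=f^{[\pm1]}$. Let $\Vc_n$ be the
irreducible unitary $SU(2)$-module of dimension $n+1$. The generator $Z$ has
eigenvalues $n,n-2,\dots,-n$ on $\Vc_n$. Set
$\chi_n=\chi_n(h)=\tr_{\Vc_n}e^{hZ}$, so that
$\chi_n^2=1+\chi_{n-1}\chi_{n+1}$.

Given $n,s$, let $l=\min(n,s)$ and $c_j=(n+s)/2-j$ for $0\le j<l$. Note that
$c_j\ge1$. Define the $R$-matrix on $\Vc_n\otimes\Vc_s$ and a scalar
polynomial by
\[
R_{n,s}(u+i/2)\big|_{\Vc_{n+s-2k}}=\prod_{j<k}(u-ic_j)\prod_{k\le j<l}(u+ic_j),
\qquad \psi_{n,s}(u)=\prod_{j<l}(u^2+c_j^2).
\]
For complex $z_1,\dots,z_k$, the transfer matrices on
$\Vc_{s_1}\otimes\dots\otimes\Vc_{s_k}$ are
\[
\Tc_n(u)=\tr_{\Vc_n}\bigl(e^{hZ}R_{n,s_k}(u-z_k)\cdots R_{n,s_1}(u-z_1)\bigr),
\qquad \Tc_0=1,
\]
where $e^{hZ}$ acts on $\Vc_n$. The polynomial $\Tc_n$ has leading coefficient
$\chi_n$. The next theorem collects the standard fusion relations.

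\begin{thm}[\cite{KRS}, \cite{KR}, see also \cite{KNS}]\label{fusion}
The operators $\Tc_n(u)$ commute, and
\begin{equation}\label{Tsys}
\Tc_n^+\Tc_n^-=\prod_a\psi_{n,s_a}(u-z_a)
+\Tc_{n-1}\Tc_{n+1}\prod_{a:\,s_a=n}(u-z_a),\qquad n\ge1.
\end{equation}
If the factors come in pairs $\Vc_{s_a}\otimes\Vc_{s_a}$ with parameters
$x_a\pm i/2$, then the polynomials $\chi_n\prod_a\psi_{n,s_a}(u-x_a)$, with
one factor for each pair, form a joint eigenvalue.
\end{thm}

The last eigenvalue comes from the one-dimensional composition factor of each
pair as a module over the Yangian.

The Heisenberg chain is the case $k=L$, $s_a=1$, $z_a=0$, $h=0$. Denote its
transfer matrices by $T_s(u)$ for $s\ge1$, and set $T_0(u)=u^L$. They generate
the Bethe algebra. Since $R_{1,1}(u)=u-i/2+i\sigma_{1,2}$, we have
\begin{equation}\label{ham}
H+L=i\,T_1(i/2)^{-1}\,T_1'(i/2).
\end{equation}

\begin{thm}[\cite{MTV1}, {\cite[Section~8]{MTV2}}]\label{spectrum}
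The space $(\C^2)^{\otimes L}$ is the direct sum of the joint eigenspaces of
$T_1(u)$, and these are irreducible $SU(2)$-modules. The eigenspaces of spin
$L/2-M$ are in bijection with the spaces of polynomials that have a basis
$P,Q$ with
\[
P^+Q^--P^-Q^+=u^L,\qquad \deg Q=M<\deg P.
\]
The corresponding eigenvalue of $T_1$ is $P^{[2]}Q^{[-2]}-P^{[-2]}Q^{[2]}$.
\end{thm}

We call these eigenspaces \emph{eigenstates}, and write $T_s$ also for the
eigenvalues. Relation \eqref{Tsys} reads
\begin{equation}\label{Y}
\frac{T_s^+T_s^-}{\psi_{s,1}^L}=1+Y_s,\qquad\text{where}\quad
Y_s=\frac{T_{s-1}T_{s+1}}{\psi_{s,1}^L}.
\end{equation}
By the Pl\"ucker relation, the determinants
$P^{[s+1]}Q^{[-s-1]}-P^{[-s-1]}Q^{[s+1]}$ obey the same recursion, so they are
equal to $T_s$. It follows that
\begin{equation}\label{three}
T_n\,Q^{[n-1]}=T_0^{[n]}\,Q^{[-n-1]}+T_{n-1}^-\,Q^{[n+1]},\qquad n\ge1.
\end{equation}
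We normalize $Q=\prod_j(u-u_j)/\max(1,|u_j|)$.

\begin{lem}\label{unitary}
The polynomials $T_s$ and $Q$ have real coefficients. For $u\in\C$ and
$x\in\R$,
\[
|T_s(u)|\le(s+1)(|u|+s+1)^L,\qquad
|T_s(x\pm i/2)|\le(s+1)\,|x+i(s+1)/2|^L.
\]
\end{lem}

\begin{proof}
We have $R_{s,1}(u)=u+i\sum_\alpha S^\alpha\otimes\sigma^\alpha$, where
$S^\alpha$ are the Hermitian spin matrices and $\sigma^\alpha$ the Pauli
matrices. For real $u$, taking the adjoint of $T_s(u)$ replaces $S^\alpha$ by
$-\overline{S^\alpha}$, which is an equivalent representation. So $T_s(u)$ is
self-adjoint. The polynomial solutions of \eqref{three} for $n=1$ form the
span of $P$ and $Q$. This span is therefore stable under conjugation, and $Q$,
which has the least degree, is real.

The operator $R_{s,1}(u)$ is normal with eigenvalues $u+is/2$ and
$u-i(s+2)/2$. For $u=x+i/2$ both have modulus $|x+i(s+1)/2|$. The partial
trace over $\Vc_s$ has norm at most $s+1$. This gives the bounds.
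\end{proof}

\section{Limits of the transfer matrices}\label{transfer}

Let $\Pi=\{|\Im z|<1/2\}$. The Green function of $\Pi$ with pole at $x\in\R$
is $g(z-x)$, where
\[
g(z)=-\log|\tanh(\pi z/2)|,\qquad \partial_yg(x+i/2)=-2\pi K(x).
\]
Here and below $y=\Im z$. The Poisson formula for $\Pi$ at real points is
$f=K*(f^++f^-)$. Set
\[
\gamma(z)=\log\Bigl|\frac{\sqrt2\,\Gamma(3/4-iz/2)}{\Gamma(1/4-iz/2)}\Bigr|,
\qquad m_s(z)=\gamma\bigl(z+i\tfrac{s+1}2\bigr)+\gamma\bigl(\bar z+i\tfrac{s+1}2\bigr).
\]
The function $\gamma$ is harmonic for $y>-1/2$, and
$\gamma^++\gamma^-=\log|z|$. By Stirling's formula,
$\gamma=\frac12\log|z|+O(|z|^{-1})$ for $y\ge0$, and this expansion can be
differentiated. So $m_s$ is harmonic for $|y|<(s+2)/2$, and for $|y|<(s+1)/2$,
\begin{equation}\label{m}
m_s^++m_s^-=m_{s-1}+m_{s+1}=\log|\psi_{s,1}|,\qquad s\ge1.
\end{equation}
Also $m_s(x\pm i/2)=\log|x+i(s+1)/2|$ for all $s\ge0$.

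For an eigenstate, set $t_s^L=L^{-1}\log|T_s|$ and $D_s^L=m_s-t_s^L$. These
functions are invariant under $z\mapsto\bar z$, and $D_0^L=g$. By
Lemma~\ref{unitary} and the maximum principle,
\begin{equation}\label{Dpos}
D_s^L\ge-L^{-1}\log(s+1)\quad\text{on }\Pi.
\end{equation}
Formulae \eqref{Y} and \eqref{m} give, for $|y|<1$ and $x\in\R$,
\begin{equation}\label{YD}
L^{-1}\log|Y_s|=-D_{s-1}^L-D_{s+1}^L,\qquad
L^{-1}\log(1+Y_s(x))=-2D_s^L(x+i/2).
\end{equation}

We use the following compactness theorem \cite[Theorem~4.1.9]{H}. A sequence
of subharmonic functions on $\C$, locally bounded above, has a subsequence
that either tends to $-\infty$ locally uniformly, or converges in
$L^1_{\rm loc}$ to a subharmonic function. In the second case the Riesz
measures converge vaguely, and a continuous upper bound for the limit on a
compact set holds for the subsequence up to $o(1)$.

Let $\mu^L$ be the counting measure of the Bethe roots divided by $L$. Call a
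sequence of eigenstates with $L\to\infty$ \emph{convergent} if $\mu^L$ has a
vague limit $\mu$, and every $t_s^L$ has a limit $t_s$ in one of the two senses
above. Every sequence has a convergent subsequence. Fix a convergent sequence.

By \eqref{Dpos}, the function $D_s=m_s-t_s$ is either identically zero on
$\Pi$, or positive everywhere on $\Pi$, possibly infinite. Call $s\ge1$
\emph{regular} if $D_{s-1}$ or $D_{s+1}$ is positive. Call $s=0$ regular too.
We denote the total mass of a measure $\nu$ by $|\nu|$.

\begin{lem}\label{holes}
Let $s\ge1$ be regular. Then $Y_s$ is exponentially small on compact subsets
of $\Pi$. On compact subsets of $\{0<|y|<1\}$, the polynomial $T_s$ has no
zeros for large $L$, and $D_s^L\to D_s$ uniformly. The Riesz measure $\rh_s$
of $t_s$ in $\Pi$ is supported on $\R$, has mass at most $1$, and
\begin{equation}\label{green}
D_s(z)=\int g(z-x)\,d\rh_s(x),\qquad |y|<1.
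\end{equation}
\end{lem}

\begin{proof}
The first claim follows from \eqref{Dpos}, \eqref{YD}, and the compactness
theorem. Then \eqref{Y} excludes the zeros, and $D_s^L(x+i/2)\to0$ by
\eqref{YD}. So $t_s\not\equiv-\infty$, the harmonic functions $D_s^L$ converge
locally uniformly on $\{0<|y|<1\}$, and $D_s$ vanishes on $\partial\Pi$.

By the Riesz decomposition, the two sides of \eqref{green} differ in $\Pi$ by
a nonnegative harmonic function vanishing on $\partial\Pi$, that is, by
$(Ae^{\pi x}+A'e^{-\pi x})\cos\pi y$. Since $t_s$ is subharmonic on $\C$ and
$t_s\le\log(|z|+s+1)$, the mean of $|t_s|$ over $|z|<r$ is $O(\log r)$. Hence
$A=A'=0$. Both sides of \eqref{green} continue harmonically across
$\partial\Pi$.
\end{proof}

Formula \eqref{green} also holds for $s=0$.

\begin{lem}\label{centers}
Let $n-1,n,n+1$ be regular. Then the Riesz measure of $t_n$ in $\Pi+i$ is the
translate by $i$ of a measure $\rho_n$ on $\R$, and \eqref{BT} holds. In each
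compact subset of $\Pi+i$, the zeros of $T_n$ for large $L$ are simple, are
within $e^{-cL}$ of $\R+i$, and are at least $c/L$ apart, for some $c>0$.
\end{lem}

\begin{proof}
On compact subsets of $\{0<y<1\}$, the function $\ell=L^{-1}\log Y_n$ is
holomorphic for large $L$, and $\Re\ell\to-D_{n-1}-D_{n+1}$ with all
derivatives. By \eqref{green}, this limit vanishes only on the line $y=1/2$.
Its derivative in $y$ on that line is $2\pi K*(\rh_{n-1}+\rh_{n+1})>0$.
Therefore $\ell$ is bi-Lipschitz, uniformly in $L$, on a thin rectangle around
any segment of the line. On the segment, $\Re\ell$ is exponentially small by
\eqref{YD} and Lemma~\ref{holes}.

The zeros of $1+Y_n$ are the points where $L\ell/(\pi i)$ is an odd integer.
So they are simple, $c/L$-separated, and exponentially close to the line.
Their counting measure divided by $L$ tends to $K*(\rh_{n-1}+\rh_{n+1})\,dx$.
By \eqref{Y}, they are the zeros of $T_n^+$ together with those of $T_n^-$.
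\end{proof}

Call the sequence \emph{nondegenerate} if all $D_n$ are positive on $\Pi$.

\begin{cor}\label{nondeg}
If $D_n$ and $D_{n+1}$ are both positive for infinitely many $n$, then the
sequence is nondegenerate. For a nondegenerate sequence, \eqref{BT} holds for
all $n\ge1$, the measures $\rho_n,\rh_n$, $n\ge1$, have densities at most $1$,
and
\begin{equation}\label{mass}
2\sum_{n\ge1}n|\rho_n|=1-\lim_{n\to\infty}|\rh_n|.
\end{equation}
\end{cor}

\begin{proof}
Set $b_n=|\rh_n|$ for regular $n$, and $b_n=0$ otherwise. If $n\ge1$ and
$b_n>0$, then $n-1,n,n+1$ are regular. Since $\int K=1/2$, integration of
\eqref{BT} gives
\[
b_{n-1}-2b_n+b_{n+1}=2|\rho_n|\ge0.
\]
If $b_n=0$, the left-hand side is trivially nonnegative. So the sequence $b_n$
is convex and bounded, hence nonincreasing. By assumption, infinitely many
$b_n$ are positive, so all of them are. The bound on the densities follows
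from $K\le1/2$, and \eqref{mass} follows by summation by parts.
\end{proof}

\section{Limits of the Bethe roots}\label{roots}

The functions $U^L=L^{-1}\log|Q|$ converge in $L^1_{\rm loc}$ to
\[
U(z)=\int\log\frac{|z-u|}{\max(1,|u|)}\,d\mu(u).
\]
Set $V=U-\gamma$. We have $|\mu|\le1/2$ and
\begin{equation}\label{growth}
V(z)\le(|\mu|-1/2)\log(1+|z|)+O(1),\qquad y\ge0.
\end{equation}

Let $\Omega=\{0<y<1/2\}$. For $z\in\Omega$, let $z_n=z$ for even $n$, and
$z_n=\bar z+i/2$ for odd $n$. The points $p_n=z_n+in/2$ are obtained from $z$
by successive reflections in the lines $y=1/2,\,1,\,3/2,\dots$. Set
\[
v_n=V(p_n),\qquad \delta_n=D_n(z_{n+1}),\qquad n\ge0.
\]

\begin{lem}\label{twice}
For almost every $z\in\Omega$ and all $n\ge1$, the maximum of
\[
v_{n-1}-\delta_n,\qquad v_n,\qquad v_{n+1}-\delta_{n-1}
\]
is attained at least twice.
\end{lem}

\begin{proof}
Pass to a subsequence along which $U^L$ and all $t_s^L$ converge almost
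everywhere. Evaluate \eqref{three} at $z_{n-1}$. By reality, its three terms
grow with the exponents
\[
t_n(z_{n-1})+U(p_{n-1}),\qquad \gamma(p_{n-1})+\gamma(p_{n+1})+U(p_n),\qquad
t_{n-1}(z_n)+U(p_{n+1}).
\]
The largest exponent must occur twice. Now use
$m_n(z_{n-1})=\gamma(p_n)+\gamma(p_{n+1})$ and
$m_{n-1}(z_n)=\gamma(p_{n-1})+\gamma(p_n)$, and subtract
$\gamma(p_{n-1})+\gamma(p_n)+\gamma(p_{n+1})$.
\end{proof}

\begin{lem}\label{spin}
If $|\mu|<1/2$, then the sequence is nondegenerate.
\end{lem}

\begin{proof}
As $r\to\infty$, the function $r(\partial_yV)(r\zeta)$ tends to
$(|\mu|-1/2)\Im\zeta/|\zeta|^2$ in $L^1$ on the square $[1,2]+i[1,2]$. For the
term $U$, this is dominated convergence with respect to $\mu$. So on the
dilated square, $r\,\partial_yV\le-c+e$, where $c>0$ is fixed and the mean of
the function $e\ge0$ tends to zero.

By averaging, there are arbitrarily large $n$ such that, for a set of $x$ of
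positive measure, the integral of $e(x+iy)$ over $(n-1)/2<y<(n+3)/2$ is less
than $c/4$. Take $z$ with such a real part and $1/8<\Im z<3/8$. Consecutive
points $p_j$ are then at least $1/4$ apart. As $V$ is absolutely continuous on
almost every vertical line, we get $v_{n-1}>v_n>v_{n+1}>v_{n+2}$ on a set of
positive measure. Lemma~\ref{twice} gives $\delta_n>0$ and $\delta_{n+1}>0$.
Apply Corollary~\ref{nondeg}.
\end{proof}

Let the sequence be nondegenerate. For $z$ as in Lemma~\ref{twice}, let
$k=k(z)$ be the least $k\ge0$ with $v_{k+1}>v_k$, and $k=\infty$ if there is
none. Since all $\delta_n$ are positive, Lemma~\ref{twice} yields
\begin{equation}\label{turn}
v_n=v_{n-1}-\delta_n\quad\text{for }1\le n<k,\qquad
v_{n+1}=v_n+\delta_{n-1}\quad\text{for }n>k.
\end{equation}
For $w\in\Pi$ and $n\ge1$, set
\[
W_n(w)=D_n(w)+\begin{cases}D_{n+1}(w-i/2),&\Im w\ge0,\\
D_{n-1}(w+i/2),&\Im w\le0.\end{cases}
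\]
This function is continuous and positive. The second summand vanishes on $\R$,
where its normal derivative jumps by $2\pi K*(\rh_{n-1}+\rh_{n+1})$. So by
\eqref{BT}, the Laplacian of $W_n$ is $2\pi\rho_n$.

\begin{prop}\label{macro}
Assume one of the following:
\begin{enumerate}
\item[i)] $|\mu|<1/2$;
\item[ii)] the sequence is nondegenerate, and $0$ lies in the support of every
$\rho_n$.
\end{enumerate}
Then $U$ is continuous,
\begin{equation}\label{VW}
V^{[n-1]}-V^{[n+1]}=W_n\quad\text{on }\Pi,\qquad n\ge1,
\end{equation}
and for every bounded continuous function $f$,
\begin{equation}\label{mu}
\int f\,d\mu=\sum_{n\ge1}\sum_{j=1}^n\int_\R f\bigl(x+i(n+1-2j)/2\bigr)\,d\rho_n(x).
\end{equation}
\end{prop}

\begin{proof}
We claim that $k(z)=\infty$ almost everywhere. In case i), the sequence is
nondegenerate by Lemma~\ref{spin}, and $v_n\to-\infty$ by \eqref{growth}. So
the claim follows from \eqref{turn}. For case ii), see the Appendix.

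Adding two consecutive equalities \eqref{turn} gives \eqref{VW} almost
everywhere, except when $n=1$ and $\Im w<0$. In that case add the equalities
\[
V(w)-V(\bar w)=\gamma(\bar w)-\gamma(w)=D_0(w+i/2),\qquad
V(\bar w)-V(w+i)=D_1(w).
\]
Take the Laplacian of \eqref{VW} and sum over $n,n+2,\dots$. Since $\mu$ is
finite, its restriction to $\Pi+i(n-1)/2$ is the translate of
$\rho_n+\rho_{n+2}+\cdots$. Together with the symmetry of $\mu$, this gives
\eqref{mu}.

By Corollary~\ref{nondeg}, $\sum_n\rho_n(I)\le N|I|+1/N$ for any interval $I$
and any $N$. So a disc of radius $r<1/4$ has $\mu$-measure $O(\sqrt r)$. Hence
$U$ is continuous, and \eqref{VW} holds everywhere.
\end{proof}

\section{Strings}\label{strings}

Formula \eqref{mu} describes the roots on the scale of order one. We now pass
to the exponentially small scale. Roots are counted with multiplicities.

\begin{prop}\label{micro}
Under the assumptions of Proposition~\ref{macro}, let $B,\eps>0$. There are
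$N$ and $c>0$, depending only on $B,\eps$, and the measures $\rh_n$, with the
following property. For large $L$, there is a family of disjoint
$e^{-cL}$-strings of lengths at most $N$ that contains all but at most $\eps L$
of the roots in the disc $|u|\le B$. The number of its strings of length $n$
with centers in an interval $I\subset[-B,B]$ differs from $L\rho_n(I)$ by at
most $\eps L$.
\end{prop}

\begin{proof}
Choose $N$ with $\sum_{n>N}n|\rho_n|<\eps/3$. For $n\le N$, define the
\emph{$n$-centers} as the real parts of the zeros of $T_n$ in
$[-B,B]+i[3/4,5/4]$. They are described by Lemma~\ref{centers}. Given
$\lambda>0$, call a center $x$ \emph{good} if
\[
\#\{j:|\Re u_j-x|\le r\}\le\lambda Lr\qquad\text{for all }r\ge1/L.
\]
By the Vitali covering lemma, the other centers lie in intervals of lengths at
least $1/L$ and of total length at most $3/\lambda$. The $n$-centers are
separated, so there are $O(L/\lambda)$ such centers. Fix $\lambda$ so that
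their number is less than $\eps L/(3N)$.

Let $\delta=e^{-c_0L}$, where $c_0>0$ is small and will be fixed below.
Consider the union of the open discs of radius $\delta$ around the good centers
and around all points $u_j+il/2$, $|l|\le N+1$. Let $\Cc$ be a connected
component containing a good center $x$. Only a bounded number of the discs are
centered within $1/L$ of $x$. Hence $\Cc$ has diameter $O(\delta)$. Also $\Cc$
is invariant under conjugation.

Let $z\in\partial\Cc+il/2$ with $|l|\le N+1$. There are no roots at distance
less than $\delta$ from $z$, and at most $\lambda(Lt+1)$ roots within distance
$t$. For $0<r<1$, let $U_r^L$ be obtained from $U^L$ by replacing each
$|z-u_j|$ by $\max(|z-u_j|,r)$. Then
\[
U_r^L(z)-U^L(z)\le\frac1L\int_\delta^r\lambda(Lt+1)\,\frac{dt}t\le\lambda(r+c_0).
\]
The functions $U_r^L$ converge locally uniformly, and their limit is at least
$U$. Therefore
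\begin{equation}\label{lower}
U^L(z)\ge U(z)-\lambda(r+c_0)-o(1).
\end{equation}
Since $U$ is continuous, we also have $U^L\le U+o(1)$ on compact sets.

Compare the two terms on the right-hand side of \eqref{three} on
$\partial\Cc+i$. At the point $x+i$, the limiting exponent of the first term
exceeds that of the second by
\[
V\bigl(x+i\tfrac{n-1}2\bigr)-V\bigl(x+i\tfrac{n+3}2\bigr)=D_n(x)+D_{n+2}(x),
\]
see \eqref{VW}. This quantity has a positive minimum over $|x|\le B$,
$n\le N$. Choose $r$ and $c_0$ so that $\lambda(r+c_0)$ is smaller than that
minimum, and $c_0$ is smaller than the constants in Lemma~\ref{centers}. Then
by \eqref{lower} the first term dominates on $\partial\Cc+i$ for large $L$.

Let $q_l=q_{-l}$ be the number of roots in $\Cc+il/2$. By Rouch\'e's theorem,
$q_{n-1}-q_{n+1}$ is the number of zeros of $T_n$ in $\Cc+i$. This is at least
the number $e_n$ of good $n$-centers in $\Cc$. Hence
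\[
q_l\ge e_{|l|+1}+e_{|l|+3}+\cdots,\qquad\text{where }e_n=0\text{ for }n>N.
\]
So we can choose disjoint $O(\delta)$-strings, one of length $n$ for each good
$n$-center in $\Cc$. Different components use different roots. The $n$-centers
have limiting density $\rho_n$, so comparison with \eqref{mu} shows that these
strings miss at most $\eps L$ roots in the disc. Take $c=c_0/2$.
\end{proof}

\begin{thm}\label{all}
For any $\kappa,\eps,B>0$, there are $N$, $c>0$, and $L_0$ with the following
property. For every eigenstate with $L\ge L_0$ and spin at least $\kappa L$,
all but at most $\eps L$ of the Bethe roots in the disc $|u|\le B$ belong to
disjoint $e^{-cL}$-strings of lengths at most $N$.

Every vague limit of the measures $\mu^L$ of such eigenstates, as
$L\to\infty$, has the form \eqref{mu}, where $\rho_n$ and $\rh_n$ are
nonnegative and satisfy \eqref{BT}.
\end{thm}

\begin{proof}
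A convergent sequence of such eigenstates has $|\mu|\le1/2-\kappa$, so
Propositions~\ref{macro} and~\ref{micro} apply. If the first claim failed,
there would be a counterexample with $N=L_0=j$ and $c=1/j$ for every $j$. A
convergent subsequence of these would contradict Proposition~\ref{micro}.
\end{proof}

\section{Gaudin--Takahashi equations}\label{tba}

From now on $h\ge0$; the other sign is obtained by reversing all spins. A
\emph{source} is a sequence $d=(d_1,d_2,\dots)$ of bounded continuous real
functions on $\R$, almost all equal to zero. Consider the system
\begin{equation}\label{theta}
\theta_n=K*\log\bigl(1+e^{\theta_{n-1}+\theta_{n+1}+d_n}\bigr),\quad n\ge1,
\qquad\theta_0=0,\qquad\|\theta_n-nh\|=o(n),
\end{equation}
for bounded functions $\theta_n$, where $\|\cdot\|$ is the supremum norm. Set
$\eta_n=e^{\theta_{n-1}+\theta_{n+1}+d_n}$. For
$d^\beta=(-2\pi\beta K,0,0,\dots)$, this system is equivalent to \eqref{GT}
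with bounded $\log\eta_n$ and a uniform limit. For $d=0$, it is solved by
$\theta_n=\log\chi_n$.

We will use the following remark several times. Let $c_n\ge0$ be almost all
zero. If $\eps_0=0$ and $\eps_n=o(n)$, then
\begin{equation}\label{convex}
2\eps_n\le\eps_{n-1}+\eps_{n+1}+c_n\ \text{ for all }n\ge1\quad\Longrightarrow\quad
\eps_n\le\sum_k\min(n,k)\,c_k.
\end{equation}
Indeed, the difference of the two sides of the last inequality is convex,
vanishes at $n=0$, and is $o(n)$.

\begin{lem}\label{exist}
System \eqref{theta} has a unique solution. The solutions for two sources
satisfy $\|\theta_n-\theta_n'\|\le\sum_k\min(n,k)\,\|d_k-d_k'\|$. In
particular, $\|\theta_n-\log\chi_n\|$ is bounded.
\end{lem}

\begin{proof}
The function $\log(1+e^t)$ is increasing and $1$-Lipschitz. So \eqref{convex}
gives the estimate and uniqueness. The constants
$\log\chi_n\pm\sum_k\min(n,k)\|d_k\|$ form a supersolution and a subsolution.
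Monotone iteration between them converges to a solution.
\end{proof}

Set $F(d)=F(d;h)=\theta_1(0)$. Consider the linear system
\begin{equation}\label{linear}
\hat\rho_n=\omega_n\,K*(\hat\rho_{n-1}+\hat\rho_{n+1}),\quad n\ge1,\qquad
\omega_n=\frac{\eta_n}{1+\eta_n},\qquad\hat\rho_0=\rh_0.
\end{equation}
Its Neumann series is a sum over the paths of a simple random walk that starts
at $1$ and is absorbed at $0$. It is dominated by the series for
$\omega_n=1$, for which all masses are $1$. So it defines a solution with
$\hat\rho_n>0$ everywhere and $|\hat\rho_n|\le1$. By \eqref{convex}, this is
the only solution with bounded masses.

\begin{lem}\label{derivative}
Let $d'$ be obtained from $d$ by adding a function $\Delta$ to $d_s$. Then
\[
F(d')-F(d)=\int\Delta\,\hat\rho_s\,dx+o(\|\Delta\|).
\]
If $\Delta\ge0$, then $F(d')-F(d)\ge\int\Delta\,\hat\rho_s\,dx$.
\end{lem}

\begin{proof}
The differences $\xi_n=\theta_n'-\theta_n$ satisfy $\|\xi_n\|\le s\|\Delta\|$ and
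\[
\xi_n=K*\bigl(\tilde\omega_n\,(\xi_{n-1}+\xi_{n+1}+d_n'-d_n)\bigr),
\]
where $\tilde\omega_n$ is the mean of $e^t/(1+e^t)$ between $\log\eta_n$ and
$\log\eta_n'$. Iterate this equation. The remainder tends to zero, because the
walk is absorbed almost surely. We obtain
$\xi_1(0)=\int\Delta\,\tilde\rho_s\,dx$, where $\tilde\rho_s$ is the Neumann
series for $\tilde\omega$. As $\|\Delta\|\to0$, we have
$\tilde\omega_n\to\omega_n$, so $\tilde\rho_s\to\hat\rho_s$ in $L^1$ by
dominated convergence. If $\Delta\ge0$, the iteration gives $\xi_n\ge0$. Then
$\tilde\omega_n\ge\omega_n$ and $\tilde\rho_s\ge\hat\rho_s$.
\end{proof}

\section{Bethe algebra of the auxiliary chain}\label{aux}

\begin{thm}\label{moments}
Let $s_1,\dots,s_k\ge1$ and $0<\Im w_a<1$ for $a=1,\dots,k$. Set
$d_n(x)=-2\sum_{a:\,s_a=n}g(w_a-x)$. Then
\[
\lim_{L\to\infty}\frac1L\log\tr\Bigl(e^{hZ}\prod_aT_{s_a}(w_a)\,T_{s_a}(\bar w_a)\Bigr)
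=2\sum_am_{s_a}(w_a)+F(d).
\]
\end{thm}

The proof occupies this section. Consider the transfer matrices $\Tc_n$ on
$\bigotimes_a(\Vc_{s_a}\otimes\Vc_{s_a})$ with parameters $-w_a,-\bar w_a$.
The trace in the theorem equals $\tr\Tc_1(0)^L$, because both are the trace of
the same rectangular array of $R$-matrices.

Let $\Lambda_n(u)$ be a joint eigenvalue of the operators $\Tc_n(-u)$. It is a
polynomial of even degree with leading coefficient $\chi_n$. By \eqref{Tsys},
\begin{equation}\label{Lsys}
\Lambda_n^+\Lambda_n^-=\Psi_n+\Phi_n\Lambda_{n-1}\Lambda_{n+1},\qquad\Lambda_0=1,
\end{equation}
where for real $x$,
\[
\Psi_n(x)=\prod_a|\psi_{n,s_a}(x-w_a)|^2>0,\qquad
\Phi_n(x)=\prod_{a:\,s_a=n}|x-w_a|^2>0.
\]
Set $\nu_n=K*\log\Psi_n$. By \eqref{m} and the Poisson formula,
$\nu_1(0)=2\sum_am_{s_a}(w_a)$. Moreover,
\begin{equation}\label{source}
\log\Phi_n+\nu_{n-1}+\nu_{n+1}-\log\Psi_n=d_n.
\end{equation}
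To check this, note that $\psi_{n,s}^+\psi_{n,s}^-/(\psi_{n-1,s}\psi_{n+1,s})$
equals $u^2+1/4$ for $n=s$, and $1$ otherwise. For $\Im w_a<1/2$, apply the
Poisson--Jensen formula in $\Pi$ to $\psi_{n,s_a}(u-w_a)$, which has no zeros
there, and to $u-w_a$. The general case follows by harmonic continuation in
$w_a$.

Let $r_n(u)=\prod_a(|u|+n)^{2\min(n,s_a)}$. The explicit eigenvalues of the
normal operators $R_{n,s}$ give
\begin{equation}\label{norm}
\|\Tc_n(-u)\|\le C\chi_nr_n(u),\qquad u\in\overline\Pi,
\end{equation}
and the same bound for the derivatives in $w_a$ and $\bar w_a$. On $\R$, the
ratios $\Psi_n/r_n^2$ and $e^{\nu_n}/r_n$ lie between two positive constants.
All constants here are independent of $n$ and $u$, and locally uniform in
$w=(w_1,\dots,w_k)$.

Recall that for a polynomial $f$ and real $x$,
\begin{equation}\label{jensen}
\log|f(x)|\le\bigl(K*\log|f^+f^-|\bigr)(x),
\end{equation}
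with equality if and only if $f$ has no zeros in $\Pi$. Let $\theta$ be the
solution of \eqref{theta}.

\begin{lem}\label{attained}
There is a joint eigenvalue $\Lambda^*$ such that
$\Lambda_n^*=e^{\nu_n+\theta_n}$ on $\R$ for all $n$.
\end{lem}

\begin{proof}
Let $G$ be the set of $w$ for which the claim holds. If all $\Im w_a=1/2$,
then $d=0$, and the eigenvalue in Theorem~\ref{fusion} equals
$\chi_ne^{\nu_n}$ by \eqref{jensen}. So $G$ is nonempty. It is closed, by
Lemma~\ref{exist} and compactness of the set of unit vectors. It remains to
show that $G$ is open.

Let $w^0\in G$, with eigenvalue $\Lambda^0$. By \eqref{Lsys} and
\eqref{source}, we have $|\Lambda_n^0(x\pm i/2)|^2=\Psi_n(1+\eta_n)$. So
\eqref{theta} says that \eqref{jensen} is an equality, and $\Lambda_n^0$ has no
zeros in $\overline\Pi$. By Lemma~\ref{exist}, $1+\eta_n$ is comparable to
$\chi_n^2$. The minimum principle, applied to
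$\Lambda_n^0(u)/(u+in)^{\deg\Lambda_n^0}$, gives
\begin{equation}\label{min}
|\Lambda_n^0|\ge c\,\chi_nr_n\quad\text{on }\overline\Pi,
\end{equation}
with $c>0$ independent of $n$.

Take any sequence $w\to w^0$. Choose a finite linear combination of values of
the transfer matrices that separates the joint eigenvalues at $w^0$. At $w$,
it has an eigenvalue tending to the one corresponding to $\Lambda^0$. That
eigenspace contains a unit joint eigenvector, say with eigenvalue $\Lambda$.
Along a subsequence these vectors converge, and the limit has eigenvalue
$\Lambda^0$. By \eqref{norm}, its version for derivatives, and \eqref{min},
we get $\Lambda_n/\Lambda_n^0\to1$ uniformly in $n$ and $u\in\overline\Pi$.

Apply the Poisson formula to $\log(\Lambda_n/\Lambda_n^0)$. It shows that the
complex functions $\tilde\theta_n=\log\Lambda_n-\nu_n$ solve \eqref{theta} at
$w$, with principal logarithms. Their imaginary parts are uniformly small.
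Since $\log(1+e^t)$ is $1$-Lipschitz for $|\Im t|<\pi/2$, implication
\eqref{convex} gives $\tilde\theta=\theta$. So every sequence tending to $w^0$
meets $G$, and $G$ is open.
\end{proof}

\begin{lem}\label{dominant}
Every joint eigenvalue satisfies $|\Lambda_1(0)|\le\Lambda_1^*(0)$. Equality
holds only if $\Lambda_1=\Lambda_1^*$.
\end{lem}

\begin{proof}
Set $\tilde\theta_n=\log|\Lambda_n|-\nu_n$. By \eqref{jensen}, \eqref{Lsys},
and \eqref{source},
\[
\tilde\theta_n\le K*\log\bigl(1+e^{\tilde\theta_{n-1}+\tilde\theta_{n+1}+d_n}\bigr).
\]
The numbers $\eps_n=\sup\max(\tilde\theta_n-\theta_n,0)$ are bounded by
\eqref{norm}, so they vanish by \eqref{convex}. Thus
$|\Lambda_n|\le\Lambda_n^*$ on $\R$.

If $|\Lambda_1(0)|=\Lambda_1^*(0)$, then
$|\Psi_1+\Phi_1\Lambda_2|=\Psi_1+\Phi_1\Lambda_2^*$ on $\R$, which forces
$\Lambda_2=\Lambda_2^*$. The rational function $f=\Lambda_1/\Lambda_1^*$ then
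satisfies $f^+f^-=1$ and $f(\infty)=1$. It is periodic, so $f=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{moments}]
By Lemmas~\ref{attained} and~\ref{dominant}, the ratio
$\tr\Tc_1(0)^L/\Lambda_1^*(0)^L$ tends to a positive integer, and
$\log\Lambda_1^*(0)=\nu_1(0)+F(d)$.
\end{proof}

\section{Gibbs states}\label{thermal}

\begin{thm}\label{pressure}
For all real $\beta$ and $h$, formula \eqref{free} holds. Here $\eta_n$ is the
unique solution of \eqref{GT} for which each $\log\eta_n$ is bounded and the
limit is uniform on $\R$.
\end{thm}

\begin{proof}
By \eqref{Dpos} and \eqref{YD}, every eigenstate satisfies
$|Y_1(z)|\le3\,|\tanh(\pi z/2)|^L$ on $\Pi$. So for $L\ge3$, the function
$D_1^L$ is harmonic in the disc $|z-i/2|<1/4$ and vanishes at its center. It is
bounded below there by Lemma~\ref{unitary}. By Harnack's inequality, its second
derivatives near $i/2$ are bounded uniformly over all eigenstates and all $L$.

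The definition of $m_1$ gives $\partial_ym_1(i/2)=1-2\log2$. Let $E$ be the
eigenvalue of $H$. By \eqref{ham},
$\partial_yD_1^L(i/2)=-E/L-2\log2$. For $w_N=i/2-i\beta/(2N)$ we therefore
have, uniformly,
\begin{align*}
-2ND_1^L(w_N)&=-\beta\,(E/L+2\log2)+O(1/N),\\
-2Ng(w_N-x)&=-2\pi\beta K(x)+O(1/N).
\end{align*}
Apply Theorem~\ref{moments} to $N$ copies of the pair $(s,w)=(1,w_N)$, and let
$N\to\infty$ using Lemma~\ref{exist}. The limit in \eqref{free} is then
$2\beta\log2+F(d^\beta)$.
\end{proof}

By Theorem~\ref{spectrum}, the Bethe algebra and $Z$ have a common eigenbasis,
unique up to scalars. For each $L$, draw one of these vectors with probability
proportional to its eigenvalue of $e^{-\beta H+hZ}$. The draws for different
$L$ may be coupled in any way.

\begin{thm}\label{gibbs}
Let $\beta,h\in\R$. Let $\hat\rho_n$ be the solution of \eqref{linear} for the
source $d^\beta$, and set $\rho_n=\hat\rho_n/\eta_n$. Then the following holds
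almost surely.
\begin{enumerate}
\item[i)] The measures $\mu^L$ converge weakly to the measure \eqref{mu}. In
particular, $M/L$ tends to $\sum_nn|\rho_n|$.
\item[ii)] For every $\eps>0$ there are nonrandom $N$ and $c>0$ such that, for
large $L$, all but at most $\eps L$ Bethe roots belong to disjoint
$e^{-cL}$-strings of lengths at most $N$. The number of these strings of length
$n$ with centers in any interval $I$ differs from $L\rho_n(I)$ by at most
$\eps L$.
\end{enumerate}
\end{thm}

\begin{proof}
Repeat the previous proof with one more pair $(s,w)$, where $w=x+i/2+it$ and
$|t|<1/2$. For the expectation $\mathbb E$ over the draw, we obtain
\[
\lim_{L\to\infty}\frac1L\log\mathbb E\,e^{-2LD_s^L(w)}=F(d')-F(d^\beta),
\]
where $d'$ is obtained by adding $-2g(w-\cdot)=4\pi tK(x-\cdot)+O(t^2)$ to
$d^\beta_s$. By Lemma~\ref{derivative}, the right-hand side equals
$4\pi t\,(K*\hat\rho_s)(x)+o(t)$. By Markov's inequality and the
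Borel--Cantelli lemma, almost surely
\begin{equation}\label{onesided}
\limsup_{L\to\infty}\bigl(-D_s^L(x+i/2+it)\bigr)\le2\pi t\,(K*\hat\rho_s)(x)+o(t)
\end{equation}
for all $s$ and all rational $x,t$.

Fix such an outcome and any convergent subsequence. Suppose that $s\ge1$ is
regular. By Lemma~\ref{holes}, $-D_s^L(x+i/2+it)$ converges along the
subsequence to $2\pi t\,(K*\rh_s)(x)+o(t)$. Using both signs of $t$ in
\eqref{onesided}, we get $K*\rh_s=K*\hat\rho_s$. The Fourier transform of $K$
has no zeros, so $\rh_s=\hat\rho_s$. Then $D_s$ is positive and $s+1$ is
regular. Since $s=1$ is always regular, the subsequence is nondegenerate and
$\rh_s=\hat\rho_s$ for all $s$.

By \eqref{BT} and \eqref{linear}, the densities of centers are
$\hat\rho_n/\eta_n$, and they are positive everywhere. So assumption ii) of
Proposition~\ref{macro} holds. The limit does not depend on the subsequence.
By Propositions~\ref{macro} and~\ref{micro}, it remains to show that no mass
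escapes to infinity. By \eqref{mass}, this amounts to the inequality
\begin{equation}\label{escape}
\liminf_{L\to\infty}\,(1-2M/L)\ge b,\qquad b=\lim_{n\to\infty}|\hat\rho_n|.
\end{equation}

Let $t>0$. Let $\theta'$ be the solution for the source $d^\beta$ with the
constant $t$ added to its $N$-th component. Let $\theta''$ be the solution for
$d^\beta$ with $h$ replaced by $h+t$. By Lemma~\ref{exist},
$\theta_N'\le\theta_N''+O(\log N)$. The sequence
$\sup\max(\theta_n'-\theta_n'',0)$ is convex for $0\le n\le N$, so
$\theta_1'\le\theta_1''+O(N^{-1}\log N)$. Lemma~\ref{derivative} now gives, as
$N\to\infty$,
\[
tb\le F(d^\beta;h+t)-F(d^\beta;h).
\]
The free energy of a quantum spin chain with a finite-range interaction is
analytic in the coupling constants \cite{A}. By Theorem~\ref{pressure}, $F$ is
therefore differentiable in $h$, and $b\le\partial_hF$. By the same Markov and
Borel--Cantelli argument, the eigenvalue of $Z/L$ tends to $\partial_hF$ almost
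surely. This eigenvalue is at most $1-2M/L$, which proves \eqref{escape}.
\end{proof}

\appendix
\section{Proof of Proposition~\ref{macro}, case ii)}

Suppose that $k(z)<\infty$ on a set of positive measure. We derive a
contradiction.

By \eqref{growth}, the numbers $v_n$ are bounded above. So by \eqref{turn}, the
series $\sum\delta_n$ converges at some point of $\Omega$. By Harnack's
inequality, it converges to a harmonic function on $\Omega$. For fixed
$z\in\Omega$, the functions $g(z-x)$ and $K(x)$ are comparable. Hence the
numbers $\kappa_n=(K*\rh_n)(0)$ are summable.

By \eqref{BT}, the densities of $\rho_n$ and $\rh_n$ on $[-2,2]$ are
$O(\kappa_{n-1}+\kappa_{n+1})$. By \eqref{green}, it follows that
$D_n=O(\kappa_{n-1}+\kappa_n+\kappa_{n+1})$ on the part of $\overline\Pi$
where $|\Re z|\le1$. So near $0$, the series $\sum_{n\ge1}\delta_n$ and
\[
X_j=\sum_{l\ge j}W_{2l+1},\qquad j\ge1,
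\]
converge uniformly. The function $X_j$ is continuous and positive there. Its
Riesz measure lies on $\R$ and has density at most $\eps_j$ near $0$, where
$\eps_j\to0$.

By \eqref{turn}, the sequence $v_n$ has a finite limit $v_\infty$ for almost
every $z$. Since $\mu$ is finite, $\nabla V(\cdot+ij)\to0$ in $L^1_{\rm loc}$
as $j\to\infty$. So $v_\infty$ does not depend on $z$. Set
\[
f(z)=V(z)-v_\infty-\sum_{n\ge1}\delta_n(z).
\]
This function is subharmonic on $\Omega$, and $f=0$ almost everywhere on the
set where $k=\infty$. If $1\le k<\infty$, then \eqref{turn} gives
$f=v_{k-1}-v_{k+1}-2\sum_{n\ge k}\delta_n$. Also, Lemma~\ref{twice} gives
$-\delta_{k-1}\le v_{k-1}-v_{k+1}\le\delta_k$. If $k=0$, then $v_0<v_\infty$.
Thus for finite $k$,
\begin{equation}\label{fk}
f\le-\sum_{n>k}\delta_n,\qquad\text{and}\qquad
f\ge-2\sum_{n\ge k-1}\delta_n\quad\text{if }k\ge2.
\end{equation}
So $f\le0$ and $f\not\equiv0$. By Hopf's lemma, $f(z)\le-c\Im z$ near $0$, for
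some $c>0$. Since $U$ is subharmonic and symmetric, the value $f(0)$ given by
the same formula is the essential upper limit of $f(z)$ as $z\to0$ in $\Omega$.

For $w\in\Pi\setminus\R$, let $z$ be the one of $w,\bar w$ that lies in
$\Omega$. Then $w+ij=p_n(z)$ with $n=2j$ or $n=2j-1$, and in both cases
$W_{2j+1}(w)=\delta_{n+1}+\delta_{n+2}$.

\emph{Assume that $f(0)<0$.} By \eqref{fk}, the function $k(z)$ is essentially
bounded near $0$. So by \eqref{turn}, for all large $j$,
\[
V(w+ij+i)-V(w+ij)=W_{2j-1}(w)
\]
almost everywhere in a fixed small disc $O$ centered at $0$. Taking
Laplacians, we get $\mu(O+ij+i)-\mu(O+ij)=\rho_{2j-1}(O)>0$. This is
impossible for a finite measure.

\emph{Assume that $f(0)=0$.} Set $f_j(w)=V(w+ij)-v_\infty-X_j(w)$. With $n$ as
above, \eqref{turn} gives $f_j(w)=f(z)$ if $n<k(z)$. If $n\ge k(z)$, then
$v_n<v_\infty$, so $f_j(w)<-X_j(w)$. Hence $f_j(w)\le-c\,|\Im w|$ almost
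everywhere in a neighborhood of $0$ that depends on $j$.

Outside any null set there are points $z\to0$ with $f(z)\to0$. By \eqref{fk},
$k(z)\to\infty$ along them, so $f_j(z)\to0$. By upper semicontinuity,
$f_j(0)\ge0$.

Average $f_j$ over the disc $|w|<r$ with $r$ small. The mean of $V(w+ij)$ is at
least $V(ij)$. The mean of $X_j$ is at most $X_j(0)+C\eps_jr$, with an absolute
constant $C$. Therefore
\[
0\le f_j(0)\le-\frac{4c}{3\pi}\,r+C\eps_jr,
\]
which is false for large $j$. \qed

\end{document}
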